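\documentclass[12pt,a4paper]{article}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\hl}[1]{\textbf{\textit{#1}}}
\newcommand{\AB}[1]{\langle#1\rangle}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\vt}{\vartheta}
\newcommand{\ve}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\U}{\mathbf{1}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fI}{\mathfrak{I}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fu}{\mathfrak{u}}
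\newcommand{\vo}{\mathbin{\bar\otimes}}
\newcommand{\sd}{\mathbin{\triangle}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{Units of Product Systems and\\Complete Tensor Factorizations\\via Flips}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove that every complete Boolean algebra of type I factors on a separable Hilbert space has a factorizable vector. The atomless ones are therefore the factorizations of Fock space, which completes the classification begun by Araki and Woods in 1966. We then show that the type of an Arveson system is determined by its local von Neumann algebras: it is of type I exactly when all of them are type I factors, and of type III exactly when one of them is a type III factor. Finally, every complete tensor factorization of a von Neumann algebra with separable predual has normal product states and is generated by its factorizable elements.
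\end{abstract}

\section{Introduction}

All Hilbert spaces are separable. The types I, II and III of product systems were named by analogy with von Neumann algebras, but they are defined by asking how many units there are. The following theorem shows that they can be read off from actual von Neumann algebras.

\begin{thm}\label{typethm}
Let $E^\otimes=(E_t)_{t>0}$ be an Arveson system, and let $\cA_U$ be its local algebras, where $U$ runs through the open subsets of $(0,1)$.
\begin{enumerate}
\item $E^\otimes$ is of type I if and only if every $\cA_U$ is a factor of type I.
\item $E^\otimes$ is of type II if and only if every $\cA_U$ has a minimal projection and some $\cA_U$ is not a factor.
\item $E^\otimes$ is of type III if and only if some $\cA_U$ is a factor of type III.
\end{enumerate}
\end{thm}

Here is what the terms mean. An \hl{Arveson system} is a measurable family of nonzero Hilbert spaces with associative, measurable unitary identifications $E_s\otimes E_t=E_{s+t}$; see \cite{Arv89,Arv03}. A \hl{unit} is a measurable family of nonzero vectors $u_t\in E_t$ with $u_s\otimes u_t=u_{s+t}$. The system is of \hl{type I} if the tensor products of members of units are total in every $E_t$, of \hl{type III} if it has no unit, and of \hl{type II} otherwise. For $0\le s<t\le1$ put
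\[
\cA_{(s,t)}:=\U\otimes B(E_{t-s})\otimes\U\ \subset\ B(E_s\otimes E_{t-s}\otimes E_{1-t})=B(E_1),
\]
with $E_0=\C$. The \hl{local algebra} $\cA_U$ is the von Neumann algebra generated by all $\cA_{(s,t)}$ with $(s,t)\subset U$. If $E^\otimes$ is the product system of an $E_0$--semigroup $\vt$ on $B(L)$, then $\cA_{(s,t)}$ identifies with the relative commutant $\vt_s(B(L))\cap\vt_t(B(L))'$. So the theorem is equally a statement about $E_0$--semigroups, among them the dilations of Markov semigroups on type I factors.

Units are the input of dilation theory with a given product system. In Skeide \cite{Ske08} a contractive unit produces a weak dilation, and the commutant turns units into covariant representations. That there may be no unit at all was discovered by Powers \cite{Pow87}. Further examples are due to Tsirelson \cite{Tsi03} and to Izumi and Srinivasan \cite{IS08,IS10}; see Floricel \cite{Flo26} for recent work based on random sets. It is known, and easy, that local algebras are type I factors in type I, and that they have minimal projections whenever there is a unit; see \cite{IS08}. There, Izumi and Srinivasan also found type III factors among the local algebras of their Gaussian examples. The new content of Theorem \ref{typethm} is that \emph{every} system without units has such a local algebra, and that \emph{only} type I systems have nothing but type I factors.

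Behind this stands a result about continuous tensor products in general.

\begin{thm}\label{AWthm}
Every complete factorization of a nonzero Hilbert space has a factorizable vector, and its factorizable vectors are total. If the Boolean algebra has no atoms, then the factorization is unitarily equivalent to a Fock factorization.
\end{thm}

\noindent
A \hl{factorization} of $H$ over a Boolean algebra $\fB$ is a family $(\cR_a)_{a\in\fB}$ of type I subfactors of $B(H)$ with $\cR_0=\C\U$, $\cR_{a^c}=\cR_a'$ and $\cR_{a\vee b}=\cR_a\vee\cR_b$. For algebras, $\vee$ denotes the generated von Neumann algebra. Partitions are always finite. A partition $\pi$ of $1\in\fB$ gives a decomposition $H=\bigotimes_{a\in\pi}H_a$ in which $\cR_a$ is $B(H_a)$. The factorization is \hl{complete} if $\fB$ is complete and $\cR_{\bigvee a_i}=\bigvee\cR_{a_i}$ for all families $(a_i)$. This is what Araki and Woods \cite{AW66} call a complete Boolean algebra of type I factors. A nonzero vector is \hl{factorizable} if it is an elementary tensor in $H_a\otimes H_{a^c}$ for every $a$. A \hl{Fock factorization} is one of the form $\cR_a=B(\Gamma(q_aK))\otimes\U$ on the symmetric Fock space $\Gamma(K)=\Gamma(q_aK)\otimes\Gamma(q_{a^c}K)$, where $q$ is a completely additive projection valued measure on $\fB$.

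Araki and Woods proved that an atomic complete factorization is an infinite tensor product. In the atomless case they obtained Fock space under the hypothesis that the factorizable vectors are total. Tsirelson \cite{Tsi14}, answering a question of Feldman, established this hypothesis for factorizations of probability spaces, where the constant function is factorizable. Vidmar \cite{Vid23} established it whenever one factorizable vector exists. As far as we know, it has remained open whether one always does. Existence is the new part of Theorem \ref{AWthm}. We prove the rest as well, because Theorem \ref{typethm} needs it under an assumption weaker than completeness.

The restriction to type I factors can be removed, too.

\begin{thm}\label{vNthm}
Let $(M_a)_{a\in\fB}$ be a complete tensor factorization of a von Neumann algebra $M$ with separable predual. Then the supports of the normal product states have supremum $\U$, and the factorizable elements are $\sigma$--weakly total in $M$.
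\end{thm}

\noindent
By a \hl{complete tensor factorization} we mean a family of unital von Neumann subalgebras, indexed by a complete Boolean algebra, with $M_0=\C\U$, $M_1=M$ and $M_{\bigvee a_i}=\bigvee M_{a_i}$, such that for disjoint $a,b$ multiplication extends to an isomorphism $M_a\vo M_b\to M_{a\vee b}$. A normal state is a \hl{product state}, and an element is \hl{factorizable}, if it is an elementary tensor with respect to every decomposition $M=M_a\vo M_{a^c}$. For commutative $M$ with a given faithful product state, the theorem amounts to Tsirelson's. Here only a measure class need be given.

All three proofs work on two copies of the Hilbert space, with the unitaries that exchange the two copies of $H_a$. Baire's theorem forces these flips to be close to $\U$ on small elements. The \emph{product test} of Harrow and Montanaro \cite{HM13}, a tool from quantum complexity theory, turns this into closeness to an elementary tensor, with a bound independent of the number of factors. This gives existence, in Section \ref{exSEC}. In Section \ref{eqSEC} we show that several finiteness conditions on a factorization are equivalent (Theorem \ref{eqthm}), and we finish the proof of Theorem \ref{AWthm}. Sections \ref{typeSEC} and \ref{vNSEC} prove Theorems \ref{typethm} and \ref{vNthm} and may be read in either order.

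\section{Proof of Theorem \ref{AWthm}: Existence}\label{exSEC}

Let $\cR=B(H_1)\otimes\U$ be a type I factor on $H=H_1\otimes H_2$. Its \hl{flip} is the self-adjoint unitary in $\cR\vo\cR$ that exchanges the two copies of $H_1$ in $H\otimes H$. It equals $\sum_{i,j}e_{ij}\otimes e_{ji}$ for any full system of minimal matrix units, so isomorphisms preserve it. Two commuting type I factors generate a type I factor, whose flip is the product of their flips.

Fix a factorization $(\cR_a)_{a\in\fB}$ of $H\ne\{0\}$, not necessarily complete, and let $F_a$ be the flip of $\cR_a$. Then $F_aF_b=F_{a\sd b}$, where $\sd$ is the symmetric difference. For a unit vector $x$, let $\rho_a^x$ be the density operator on $H_a$ of its vector state. A computation in an orthonormal basis gives
\begin{equation}\label{trace}
\AB{x\otimes y,F_a(x\otimes y)}=\tr(\rho_a^x\rho_a^y)\ \ge\ 0.
\end{equation}
We call $p_a(x):=\tr\bigl((\rho_a^x)^2\bigr)$ the \hl{purity} of $x$ at $a$. Since $F_1$ fixes $x\otimes x$, we have $p_a(x)=p_{a^c}(x)$.

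We say a vector $x$ \hl{splits at} $a$ if it is an elementary tensor in $H_a\otimes H_{a^c}$, possibly zero. By \eqref{trace} this is equivalent to $F_a(x\otimes x)=x\otimes x$. Hence the elements at which a given vector splits are closed under $\sd$ and under complements. Also, the vectors of the unit ball that split at a given $a$ form a weakly closed set, because $x\mapsto x\otimes x$ is weakly continuous on bounded sets.

We call the factorization \hl{exhaustive} if $F_{a_n}\to\U$ strongly for every sequence of pairwise disjoint elements $a_n$. This property will come from the following variant of the classical automatic continuity argument of Banach.

\begin{lem}\label{baire}
Let $\cM$ be a von Neumann algebra with separable predual, and let $S\mapsto\alpha_S$ be a homomorphism from the group $(2^\N,\sd)$ into the automorphisms of $\cM$. Suppose that $S\mapsto\alpha_S(X)$ is locally constant on the Cantor space $2^\N$ for every $X$ in some $\sigma$--weakly dense $*$--subalgebra. Then $\|\phi\circ\alpha_{\{n\}}-\phi\|\to0$ for every $\phi\in\cM_*$.
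\end{lem}

\begin{proof}
Fix $\delta>0$ and a dense sequence $(\phi_k)$ in $\cM_*$. By Kaplansky's density theorem, the norm of a normal functional can be computed on the unit ball of the subalgebra. So $S\mapsto\|\phi\circ\alpha_S-\phi_k\|$ is lower semicontinuous, and the sets $\{S:\|\phi\circ\alpha_S-\phi_k\|\le\delta\}$ are closed. They cover $2^\N$, so one of them has an interior point $S$. For all large $n$ the same set contains $\{n\}\sd S$, and then
\[
\|\phi\circ\alpha_{\{n\}}-\phi\|=\|\phi\circ\alpha_{\{n\}\sd S}-\phi\circ\alpha_S\|\le2\delta.\qedhere
\]
\end{proof}

\begin{prop}\label{exhprop}
Suppose $\bigvee_n\cR_{a_n}$ is a type I factor for every disjoint sequence $(a_n)$. Then the factorization is exhaustive.
\end{prop}

\begin{proof}
Fix a disjoint sequence. For $S\subset\N$ the algebra $\cR_S:=\bigvee_{n\in S}\cR_{a_n}$ is a type I factor; let $F_S$ be its flip. Then $F_SF_T=F_{S\sd T}$. All $F_S$ lie in $\cR_\N\vo\cR_\N$, so after removing the multiplicity of $\cR_\N$ we may assume $\cR_\N=B(H)$.

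If $X\in\cR_{\{1,\ldots,m\}}\vo\cR_{\{1,\ldots,m\}}$, then $F_SXF_S$ depends only on $S\cap\{1,\ldots,m\}$. These $X$ are $\sigma$--weakly dense in $B(H\otimes H)$. Apply Lemma \ref{baire} to $\alpha_S=\Ad F_S$ and to the vector state of $x\otimes y$, for unit vectors $x,y$. It gives $|\AB{x\otimes y,F_{a_n}(x\otimes y)}|\to1$. By \eqref{trace} we may drop the absolute value. Hence $F_{a_n}(x\otimes y)\to x\otimes y$.
\end{proof}

The next lemma is the product test of \cite{HM13}. The inductive proof is that of Soleimanifar and Wright \cite{SW22}, with cruder constants.

\begin{lem}\label{test}
Let $x\in H_1\otimes\ldots\otimes H_n$ be a unit vector, let $F_i$ be the flip of $B(H_i)$, and put
\[
\delta(x):=1-\Bigl\|\prod_{i=1}^n\frac{\U+F_i}2\,(x\otimes x)\Bigr\|^2.
\]
Then there is a unit vector $y=y_1\otimes\ldots\otimes y_n$ with $|\AB{y,x}|^4\ge1-4\delta(x)$.
\end{lem}

\begin{proof}
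For $n=1$ take $y=x$. For $n>1$ let $x=\sum_j\sqrt{\lambda_j}\,v_j\otimes x_j$ be a Schmidt decomposition with $v_j\in H_1$ and $\lambda_1\ge\lambda_2\ge\ldots$\,. Put $v_{jk}:=(v_j\otimes v_k+v_k\otimes v_j)/\sqrt2$, and define $x_{jk}$ likewise. After reordering the factors,
\[
\frac{\U+F_1}2\,(x\otimes x)=\sum_j\lambda_j\,(v_j\otimes v_j)\otimes(x_j\otimes x_j)+\sum_{j<k}\sqrt{\lambda_j\lambda_k}\;v_{jk}\otimes x_{jk}.
\]
The vectors $v_j\otimes v_j$ and $v_{jk}$ are orthonormal, and the remaining projections act on the second tensor factor. Therefore
\[
1-\delta(x)\le\sum_j\lambda_j^2+\sum_{j<k}\lambda_j\lambda_k-\lambda_1^2\delta(x_1)\le\frac{1+\lambda_1}2-\lambda_1^2\delta(x_1).
\]
Since $2(1-\lambda_1)\ge1-\lambda_1^2$, this gives $4\delta(x)\ge1-\lambda_1^2+4\lambda_1^2\delta(x_1)$. Choose $y'$ for $x_1$ by induction and put $y:=v_1\otimes y'$. Then $|\AB{y,x}|^4\ge\lambda_1^2(1-4\delta(x_1))\ge1-4\delta(x)$.
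\end{proof}

\begin{cor}\label{idealcor}
Let $\fI$ be an ideal of $\fB$, and let $x$ be a unit vector with $p_a(x)\ge7/8$ for all $a\in\fI$. Then some nonzero vector splits at every $a\in\fI$.
\end{cor}

\begin{proof}
Let $J\subset\fI$ be finite, with join $c$. Choose a partition $\pi$ of $1$, consisting of $c^c$ and of cells below $c$, such that each member of $J$ is a join of cells. Every join of cells either lies in $\fI$ or has its complement in $\fI$. So $x$ has purity at least $7/8$ at all of them.

The projection $\prod_{a\in\pi}\frac12(\U+F_a)$ is the average of the flips of these joins. Hence $\delta(x)\le1/8$. By Lemma \ref{test}, after adjusting a phase, there is a unit vector $y_J$ that splits at every member of $J$ and has $\AB{y_J,x}\ge2^{-1/4}$. Every weak cluster point of the net $(y_J)$ is nonzero and splits at every $a\in\fI$.
\end{proof}

\begin{prop}\label{exprop}
Every exhaustive factorization has a factorizable vector.
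\end{prop}

\begin{proof}
Call $b\in\fB$ \emph{good} if some nonzero vector splits at every $a\le b$. The good elements form an ideal. Indeed, if $b_1,b_2$ are good and disjoint, take the factors in $H_{b_1}$ and in $H_{b_2}$ of two such vectors, and tensor them with any nonzero vector for $(b_1\vee b_2)^c$. We have to show that $1$ is good. Suppose it is not. Choose a maximal proper ideal $\fm$ that contains all good elements, and fix a unit vector $x$.

We claim that below every $b\notin\fm$ there is an $a\in\fm$ with $p_a(x)<7/8$. Otherwise Corollary \ref{idealcor}, for the ideal $\fI=\{a\in\fm:a\le b\}$, gives $y\ne0$ that splits at every $a\in\fI$. Choose a minimal projection $R$ of $\cR_{b^c}$ with $Ry\ne0$. The vector $Ry$ splits at $b$. It still splits at every $a\in\fI$, because $R\in\cR_{a^c}$. Now for any $a\le b$, one of the disjoint elements $a$ and $b\sd a$ lies in $\fm$, as $\fm$ is prime. In either case $Ry$ splits at $a$. So $b$ is good, contrary to $b\notin\fm$. This proves the claim.

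Put $b_1:=1$. Given $b_n\notin\fm$, choose $a_n\le b_n$ by the claim, and put $b_{n+1}:=b_n\wedge a_n^c$, which again is not in $\fm$. The $a_n$ are disjoint, and $\AB{x\otimes x,F_{a_n}(x\otimes x)}<7/8$ for all $n$. This contradicts exhaustiveness.
\end{proof}

A complete factorization satisfies the hypothesis of Proposition \ref{exhprop}. So the existence statement of Theorem \ref{AWthm} is proved.

\begin{rem}
The proof makes no distinction between atomic and atomless parts, and it does not use the results of \cite{AW66}.
\end{rem}

\section{Equivalence between finiteness conditions}\label{eqSEC}

A factorizable vector serves as a vacuum and allows us to count particles. The constructions in this section follow the spectral theory of \cite{Tsi14,Lie09,Vid23}.

Let $\Om$ be a factorizable unit vector. Its vector state is pure on every $\cR_a$. Let $Q_a\in\cR_a$ be the minimal projection that supports it. The $Q_a$ commute, and $Q_{a\vee b}=Q_aQ_b$. They generate a commutative von Neumann algebra $\cD=L^\infty(Y,\nu)$, where $\nu$ is a probability measure that defines a faithful normal state. We identify measurable subsets of $Y$ with projections.

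For a partition $\pi$ of $b\in\fB$ put $N_\pi:=\sum_{a\in\pi}(\U-Q_a)$. This increases when $\pi$ is refined. Let $N_b$ be the essential supremum of the $N_\pi$, a function with values in $\{0,1,\ldots,\infty\}$. Its spectral projections lie in $\cR_b$, and
\[
\{N_b=0\}=Q_b,\qquad N_{a\vee b}=N_a+N_b\quad\text{for disjoint }a,b.
\]
We call $N:=N_1$ the \hl{particle number} of $\Om$.

\begin{lem}\label{minlem}
Suppose there is a factorizable unit vector $\Om$, and let $(a_n)$ be a disjoint sequence. Then $\cN:=\bigvee_n\cR_{a_n}$ has a minimal projection. If $N<\infty$ almost everywhere, then $\cN$ is a type I factor.
\end{lem}

\begin{proof}
Put $R_m:=\prod_{n>m}Q_{a_n}\in\cN$ and $b_m:=a_1\vee\ldots\vee a_m$. We have $R_0\Om=\Om$. For $X\in\cR_{b_m}$ we have $R_0XR_0=\AB{\Om,X\Om}R_0$, and these $X$ are dense in $\cN$. So $R_0$ is minimal.

The projection $R_m$ commutes with $\cR_{b_m}$, and $R_0=Q_{b_m}R_m$. Since $\cR_{b_m}Q_{b_m}H$ is total in $H$, the central cover of $R_0$ in $\cN$ dominates $R_m$. If $N<\infty$, then $\sum_nN_{a_n}\le N$ shows that $R_m\uparrow\U$. A von Neumann algebra that has a minimal projection with central cover $\U$ is a type I factor.
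\end{proof}

\begin{thm}\label{eqthm}
For a factorization $(\cR_a)_{a\in\fB}$ of a nonzero Hilbert space the following are equivalent.
\begin{enumerate}
\item\label{e1} $\bigvee_n\cR_{a_n}$ is a type I factor for every disjoint sequence $(a_n)$.
\item\label{e2} The factorization is exhaustive.
\item\label{e3} There is a factorizable unit vector whose particle number is finite almost everywhere.
\item\label{e4} There is a factorizable vector, and $\bigvee_n\cR_{a_n}$ is a factor for every disjoint sequence $(a_n)$.
\end{enumerate}
If they hold, then every factorizable unit vector has finite particle number, and the factorizable vectors are total.
\end{thm}

\begin{proof}
\ref{e1}$\Rightarrow$\ref{e2} is Proposition \ref{exhprop}. The implications \ref{e3}$\Rightarrow$\ref{e4} and \ref{e4}$\Rightarrow$\ref{e1} follow from Lemma \ref{minlem}.

\ref{e2}$\Rightarrow$\ref{e3}. A factorizable unit vector exists by Proposition \ref{exprop}; let $\Om$ be any such vector. By \eqref{trace} we have $\AB{x,Q_ax}=\AB{x\otimes\Om,F_a(x\otimes\Om)}$. So $Q_{a_n}\to\U$ strongly for every disjoint sequence, that is, $\nu(N_{a_n}>0)\to0$.

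Suppose $\nu(N=\infty)>\gamma>0$. We show that every $b$ with $\nu(N_b=\infty)>\gamma$ is a disjoint join $a\vee b'$ with
\begin{equation}\label{splitb}
\nu(N_a>0)>\gamma,\qquad\nu(N_{b'}=\infty)>\gamma.
\end{equation}
Iterating this gives a disjoint sequence with $\nu(N_{a_n}>0)>\gamma$, a contradiction.

Like \cite{Tsi14}, we choose $a$ at random. Put $I:=\{N_b=\infty\}$, and take $\delta>0$ with $3\delta<\nu(I)-\gamma$. Choose $k$ with $(1-\delta)^k\le\delta$, and then a partition $\pi$ of $b$ with $\nu(I\cap\{N_\pi<k\})\le\delta$. Select each cell of $\pi$ independently with probability $\delta$. Let $a$ be the join of the selected cells and $b'$ the join of the others. At a point where $N_\pi\ge k$, the event $N_a=0$ has probability at most $\delta$. At a point of $I$ some cell has infinite particle number, so the event $N_{b'}<\infty$ has probability at most $\delta$. Hence the expectation of
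\[
\nu(I\cap\{N_a=0\})+\nu(I\cap\{N_{b'}<\infty\})
\]
is at most $3\delta$, and some selection satisfies \eqref{splitb}.

It remains to prove totality. From now on we realize $H_a$ as the subspace $Q_{a^c}H=\ol{\cR_a\Om}$. For disjoint $a,b$ the identification $H_a\otimes H_b=H_{a\vee b}$ is then the product
\[
(X\Om)\cdot(X'\Om):=XX'\Om\qquad(X\in\cR_a,\ X'\in\cR_b).
\]
Put $K:=\{N=1\}H$ and $K_a:=K\cap H_a$. The projections $q_a:=(\U-Q_a)|_K$ onto $K_a$ form a finitely additive projection valued measure. For a partition $\pi=\{a_1,\ldots,a_k\}$ of $1$, the projection
\[
P_\pi:=\{N_{a_1}=\ldots=N_{a_k}=1\}
\]
has range $K_{a_1}\otimes\ldots\otimes K_{a_k}$. We claim that
\begin{equation}\label{chaos}
Q_1\vee\bigvee\nolimits_\pi P_\pi=\U.
\end{equation}
Indeed, for $1\le k<\infty$ the set $\{N=k\}$ is covered by the sets $\{N=N_\pi=k\}$. At a point of such a set, $k$ cells of $\pi$ have particle number $1$ and the others have particle number $0$. Merging the latter into one of the former gives a partition $\pi'$ such that the point lies in $P_{\pi'}$.

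For $f\in K$ and a partition $\pi$ of $1$ put $\ve_\pi(f):=\prod_{a\in\pi}(\Om+q_af)$. This is $\Om+f$ plus a vector in $\{N\ge2\}H$. Applying this observation within each cell of $\pi$, we find for every refinement $\pi'$ of $\pi$ that
\begin{equation}\label{inner}
\AB{\ve_\pi(f),\ve_{\pi'}(g)}=\prod_{a\in\pi}\bigl(1+\AB{f,q_ag}\bigr).
\end{equation}
In particular $\|\ve_{\pi'}(f)-\ve_\pi(f)\|^2=\|\ve_{\pi'}(f)\|^2-\|\ve_\pi(f)\|^2$ and $\|\ve_\pi(f)\|^2\le e^{\|f\|^2}$. So $\ve_\pi(f)$ converges in norm to a vector $\ve(f)$. It satisfies $\AB{\Om,\ve(f)}=1$ and $\ve(f)=\ve(q_af)\cdot\ve(q_{a^c}f)$, with $\ve(q_af)\in H_a$. Thus it is factorizable.

Moreover $\|\ve(f)-\Om-f\|^2\le e^{\|f\|^2}-1-\|f\|^2$, so that $(\ve(tf)-\Om)/t\to f$ as $t\to0$. Hence $K_a$ lies in the closed span of $\ve(K_a)$. Taking products, we see that the closed span of $\ve(K)$ contains the range of every $P_\pi$. It contains $\Om=\ve(0)$, too. By \eqref{chaos} it is $H$.
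\end{proof}

\begin{proof}[End of the proof of Theorem \ref{AWthm}]
A complete factorization satisfies Condition \ref{e1}, so the vectors $\ve(f)$ are total. Suppose a net $(a_i)$ decreases to $0$. By completeness $\bigcap_i\cR_{a_i}=\C\U$. The $Q_{a_i}$ increase to a nonzero projection in this intersection, that is, to $\U$. Hence $q_{a_i}\downarrow0$, and $q$ is completely additive.

Now let $\fB$ be atomless, and fix $g\in K$ and $\delta>0$. The elements that have a partition into cells $a$ with $\|q_ag\|<\delta$ form an ideal. If this ideal were proper, there would be an ultrafilter $\fu$ disjoint from it, and $\|q_ag\|\ge\delta$ for all $a\in\fu$. This is impossible, since $\bigwedge\fu=0$ in an atomless algebra. So $\max_{a\in\pi}\|q_ag\|\to0$ along the partitions of $1$.

It follows that $\sum_{a\in\pi}|\AB{f,q_ag}|^2\to0$, while $\sum_{a\in\pi}\AB{f,q_ag}=\AB{f,g}$. By \eqref{inner},
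\[
\AB{\ve(f),\ve(g)}=e^{\AB{f,g}}.
\]
Sending $\ve(f)$ to the exponential vector of $f$ therefore defines a unitary $H\to\Gamma(K)$. Since $\ve(f)=\ve(q_af)\cdot\ve(q_{a^c}f)$, it carries $H_a\otimes H_{a^c}$ to $\Gamma(K_a)\otimes\Gamma(K_{a^c})$ factor by factor.
\end{proof}

\begin{rem}
For a general complete factorization, let $c$ be the join of the atoms. The factorization of $H_{c^c}$ is a Fock factorization. In $H_c$ the product vector $\Om$ is cyclic for the algebra generated by the factors of the atoms, so $H_c$ is their infinite tensor product with respect to $\Om$. This describes all complete factorizations.
\end{rem}

\section{Proof of Theorem \ref{typethm}}\label{typeSEC}

Let $\fB$ be the Boolean algebra of finite unions of subintervals of $(0,1)$, modulo finite sets. The algebras $\cR_{(s,t)}:=\cA_{(s,t)}$ extend to a factorization of $E_1$ over $\fB$. Every open set is a countable disjoint union of intervals. So the local algebras are exactly the algebras $\bigvee_n\cR_{a_n}$ for disjoint sequences $(a_n)$. In the same way every $E_t$ carries a factorization. Its factorizable vectors are the nonzero vectors that split at all $(0,s)$; Arveson calls them decomposable.

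We use two theorems of Arveson.
\begin{enumerate}
\item[(A)] Every Arveson system is the product system of an $E_0$--semigroup $\vt$ on some $B(L)$. See \cite{Arv03}, or \cite{Ske06} for a short proof.
\item[(B)] An Arveson system is of type I if and only if the factorizable vectors are total in every fibre. It is then isomorphic to the Fock system $\bigl(\Gamma(L^2((0,t),k))\bigr)_{t>0}$ for a Hilbert space $k$, where $k=\{0\}$ in the one-dimensional case. See \cite{Arv89,Arv97,Arv03}.
\end{enumerate}

The first consequence is that the flips are continuous in time. Let $\mathsf F$ be the flip of $B(L)$, and let $\theta$ be the $E_0$--semigroup $\vt\otimes\vt$. Then $\theta_t(\mathsf F)$ is the flip of $\vt_t(B(L))$. The factor $\vt_s(B(L))$ is generated by the commuting type I factors $\cA_{(s,t)}$ and $\vt_t(B(L))$. Hence
\begin{equation}\label{cont}
F_{(s,t)}=\theta_s(\mathsf F)\,\theta_t(\mathsf F),
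\end{equation}
which is strongly continuous in $s$ and $t$.

The second consequence concerns the closed span $D_t$ of the factorizable vectors in $E_t$. Clearly $D_{s+t}=D_s\otimes D_t$. So if one $D_t$ is nonzero, then all are. The projections $d_t$ onto $D_t$, regarded as elements of $\vt_t(B(L))'\cong B(E_t)$, satisfy $d_{s+t}=d_s\vt_s(d_t)\le d_s$. Being monotone, they are measurable in $t$. Thus the $D_t$, if nonzero, form an Arveson system, and it has a unit by (B). We conclude that $E^\otimes$ has a unit if and only if some $E_t$ has a factorizable vector, and that it is of type I if and only if $D_1=E_1$. (Compare \cite{Lie09}.)

The three conditions on local algebras in Theorem \ref{typethm} exclude each other, and every Arveson system is of one of the three types. So it suffices to prove the three ``only if'' statements.

\medskip
If $E^\otimes$ is of type I, then it is a Fock system by (B), and $\cA_U=B(\Gamma(L^2(U,k)))\otimes\U$.

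If $E^\otimes$ is of type II, then $E_1$ has a factorizable vector. By Lemma \ref{minlem} every $\cA_U$ has a minimal projection. If all $\cA_U$ were factors, then Condition \ref{e4} of Theorem \ref{eqthm} would hold. We would get $D_1=E_1$, and $E^\otimes$ would be of type I.

\medskip
Now let $E^\otimes$ be of type III. We first construct times $1=t_0>t_1>\ldots$ with $t_n\to0$, and a unit vector $\xi\in E_1$ that splits at every $I_n:=(t_n,t_{n-1})$. Start with any unit vector $x_0=z_0\in E_1$. Suppose we have
\[
x_n=z_n\otimes y_n\otimes\ldots\otimes y_1
\]
with unit vectors $z_n\in E_{t_n}$ and $y_j\in E_{t_{j-1}-t_j}$. By \eqref{cont}, $p_{(0,t)}(x_n)\to1$ as $t\to0$. The largest eigenvalue of a density operator $\rho$ is at least $\tr(\rho^2)$. So for a sufficiently small $t_{n+1}<t_n/2$ there are unit vectors $z_{n+1}\in E_{t_{n+1}}$ and $y_{n+1}\in E_{t_n-t_{n+1}}$ with $\|z_n-z_{n+1}\otimes y_{n+1}\|\le2^{-n}$. The $x_n$ converge to a vector $\xi$ as required.

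Next we choose $U$. No $E_t$ has a factorizable vector. So Corollary \ref{idealcor}, for the ideal of all elements below $I_n$, shows that $p_a(\xi)<7/8$ for some $a\le I_n$. By \eqref{cont} the function $s\mapsto p_{a\wedge(0,s)}(\xi)$ is continuous, and it starts at $1$. Hence there is $a_n\le I_n$ with
\[
p_{a_n}(\xi)=7/8.
\]
Put $\cA:=\bigvee_n\cR_{a_n}$. This is the local algebra of the union $U$ of the interiors of the $a_n$. Let $\lambda_1\ge\lambda_2\ge\ldots$ be the nonzero eigenvalues of $\rho_n:=\rho^\xi_{a_n}$; we suppress their dependence on $n$. From $\lambda_1^2\le7/8\le\lambda_1$ we get
\begin{equation}\label{eigen}
\lambda_1\ge\tfrac78,\qquad\sum_{j\ge2}\lambda_j\ge\tfrac1{16},\qquad\lambda_1/\lambda_j\ge7\quad(j\ge2).
\end{equation}

For every $m$ we have
\begin{equation}\label{dec}
\cA=\cR_{a_1}\vo\ldots\vo\cR_{a_m}\vo\bigvee\nolimits_{n>m}\cR_{a_n},
\end{equation}
and the vector state $\omega$ of $\xi$ is a tensor product with respect to \eqref{dec}. A central element $X$ of $\cA$ lies in the last tensor factor, hence in $\cR_{(0,t_m)}$. Therefore $F_{(0,t_m)}(X\otimes\U)F_{(0,t_m)}=\U\otimes X$. Letting $m\to\infty$ gives $X\otimes\U=\U\otimes X$, so $X$ is a scalar. Thus $\cA$ is a factor.

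That \eqref{eigen} forces type III belongs to the theory of infinite tensor products \cite{AW68}. We include the usual modular argument. Suppose $\cA$ is semifinite, and let $e\in\cA$ be the support of $\omega$. Then the modular group of $\omega$ on $e\cA e$ is $\Ad u_t$ for a strongly continuous unitary group $(u_t)$ in $e\cA e$. The algebra $e\cA e$ inherits the decomposition \eqref{dec}, and on its $n$th factor the modular group is $\Ad\rho_n^{it}$. Hence $u_t=\rho_1^{it}\otimes\ldots\otimes\rho_m^{it}\otimes v$ for a unitary $v$ in the last factor, and
\[
|\omega(u_t)|\le\prod_{n=1}^m\bigl|\tr\rho_n^{1+it}\bigr|\qquad\text{for all }m.
\]
Choose $\tau>0$ such that $\omega(u_t)\ne0$ on $[0,\tau]$. Then $|\tr\rho_n^{1+it}|\to1$ for every $t\in[0,\tau]$. On the other hand,
\[
1-\bigl|\tr\rho_n^{1+it}\bigr|^2=\sum_{j,l}\lambda_j\lambda_l\Bigl(1-\cos\bigl(t\log\tfrac{\lambda_l}{\lambda_j}\bigr)\Bigr)
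\ge\lambda_1\sum_{j\ge2}\lambda_j\Bigl(1-\cos\bigl(t\log\tfrac{\lambda_1}{\lambda_j}\bigr)\Bigr).
\]
By \eqref{eigen}, the mean of the right-hand side over $[0,\tau]$ is at least
\[
\frac78\cdot\frac1{16}\cdot\inf_{r\ge\tau\log7}\Bigl(1-\frac{\sin r}r\Bigr)>0
\]
for every $n$. This contradicts dominated convergence. So $\cA$ is a factor of type III, and Theorem \ref{typethm} is proved.

\begin{rem}
The set $U$ we found consists of intervals that accumulate only at $0$. For every set of this kind, the argument following \eqref{dec} shows that $\cA_U$ is a factor, whatever the type of $E^\otimes$. So there is a dichotomy. Either all these factors are of type I and there is a unit, or one of them is of type III and there is none.
\end{rem}

\section{Proof of Theorem \ref{vNthm}}\label{vNSEC}

Let $M$ act on its standard Hilbert space $H=L^2(M)$; see \cite{Haa75}. A tensor product of standard forms is standard. By uniqueness of the standard form we obtain canonical identifications $H=\bigotimes_{a\in\pi}L^2(M_a)$, compatible with refinement of partitions. They define a factorization $\cR_a:=B(L^2(M_a))\otimes\U$ of $H$ with $M_a\subset\cR_a$.

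Let $\alpha_a$ be the automorphism of $M\vo M$ that exchanges the two copies of $M_a$. The flip $F_a$ implements $\alpha_a$ and preserves the positive cone of $H\otimes H$. For $\Xi$ in this cone, with vector functional $\phi$, the Powers--St\o rmer inequality of the standard form gives
\begin{equation}\label{PS}
\|F_a\Xi-\Xi\|^2\le\|\phi\circ\alpha_a-\phi\|.
\end{equation}

Given a disjoint sequence $(a_n)$, put $a_S:=\bigvee_{n\in S}a_n$ and $b_m:=a_\N^c\vee a_1\vee\ldots\vee a_m$. By completeness, the union of the algebras $M_{b_m}\vo M_{b_m}$ is $\sigma$--weakly dense in $M\vo M$. On the $m$th of them, $\alpha_{a_S}$ depends only on $S\cap\{1,\ldots,m\}$. So Lemma \ref{baire} applies to $S\mapsto\alpha_{a_S}$. The positive cone spans $H\otimes H$, so \eqref{PS} shows that the factorization is exhaustive.

By Theorem \ref{eqthm} the factorizable vectors are total in $H$. Every factorizable unit vector defines a normal product state whose support fixes that vector. This proves the first assertion.

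\medskip
An element $X\in M$ is an elementary tensor in $M_a\vo M_{a^c}$ if and only if $\alpha_a(X\otimes X)=X\otimes X$. For the nontrivial direction let $X\ne0$, and choose normal functionals with $(\phi\otimes\psi)(X)=1$. Applying $\phi\otimes\psi$ to the second copy of $M$ gives $X=(\id\otimes\psi)(X)\otimes(\phi\otimes\id)(X)$. As for vectors, it follows that the elementary tensors in the unit ball form a $\sigma$--weakly closed set.

The factorizable elements include $\U$ and are closed under products and adjoints. So their $\sigma$--weakly closed span $\cF$ is a von Neumann subalgebra. We must show that $\cF=M$. Fix a factorizable unit vector $\Om\in H$ with vector state $\omega$. Its particle number is finite. We use the notation of Section \ref{eqSEC}, and write $P_K$ for the projection onto $K$. The slice maps $\Phi_a:=\id\otimes\,\omega|_{M_{a^c}}\colon M\to M_a$ satisfy
\begin{equation}\label{slice}
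\Phi_a(X)\Om=Q_{a^c}X\Om.
\end{equation}

We first show that
\begin{equation}\label{first}
P_KX\Om\in\ol{(\cF\cap M_b)\Om}\qquad(b\in\fB,\ X\in M_b).
\end{equation}
We may assume that $X=X^*$, $\|X\|\le1$ and $\omega(X)=0$. For a partition $\pi$ of $1$ put $X_a:=\Phi_a(X)$ and $X_\pi:=\sum_{a\in\pi}X_a\in M_b$. The projections $Q_{a^c}(\U-Q_a)$, $a\in\pi$, are orthogonal with sum $\{N_\pi=1\}$, and they map $X\Om$ to $X_a\Om$. Hence $\sum_{a\in\pi}\omega(X_a^2)\le1$, and $X_\pi\Om\to P_KX\Om$ along the partitions. The $X_a$ are commuting self-adjoint contractions, centred and independent under $\omega$. So
\[
\omega(X_\pi^4)\le\sum_{a\in\pi}\omega(X_a^4)+3\Bigl(\sum_{a\in\pi}\omega(X_a^2)\Bigr)^2\le4,
\]
and therefore $\|e^{itX_\pi}\Om-\Om-itX_\pi\Om\|\le t^2$. The unitary $e^{itX_\pi}=\prod_{a\in\pi}e^{itX_a}$ is an elementary tensor for $\pi$. Thus any $\sigma$--weak cluster point $w_t\in M_b$ of this net is factorizable, and
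\[
\|w_t\Om-\Om-itP_KX\Om\|\le t^2.
\]
Dividing by $t$ and letting $t\to0$ proves \eqref{first}.

By \eqref{slice}, the subspace $\ol{M\Om}$ is invariant under all $Q_a$, hence under $\cD$. By \eqref{chaos} it is therefore spanned by $\Om$ and the vectors
\[
P_\pi X_1\cdots X_k\Om=(P_KX_1\Om)\cdots(P_KX_k\Om)\qquad(\pi=\{a_1,\ldots,a_k\},\ X_j\in M_{a_j}).
\]
By \eqref{first} these lie in $\ol{\cF\Om}$. We have shown that
\begin{equation}\label{cyclic}
\ol{\cF\Om}=\ol{M\Om}.
\end{equation}

The state $\omega$ need not be faithful, so one more step is needed. Let $e\in M$ be its support. The support of a tensor product of states is the tensor product of the supports, so $e$ is factorizable. Consequently $e\cF e$ is the closed span of the factorizable elements that lie in $eMe$. The modular group of $\omega$ on $eMe$ is a tensor product for every $a$, so it leaves $e\cF e$ invariant. By Takesaki's theorem \cite{Tak72} there is an $\omega$--preserving conditional expectation $eMe\to e\cF e$, implemented by the projection of $\ol{eMe\Om}$ onto $\ol{e\cF e\Om}$. By \eqref{cyclic} these two spaces coincide. Hence $e\cF e=eMe$.

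Since $eH=\ol{M'\Om}$, Equation \eqref{cyclic} also shows that $\cF eH$ and $MeH$ have the same closed span. So $e$ has the same central cover $z$ in $\cF$ as in $M$. Write $z=\sum_jv_jv_j^*$ with partial isometries $v_j\in\cF$ such that $v_j^*v_j\le e$. For $X\in M$ we get
\[
Xz=\sum_{j,l}v_j\,(v_j^*Xv_l)\,v_l^*\in\cF,
\]
because $v_j^*Xv_l\in eMe=e\cF e$. As $\Om$ varies, the central projections $z$ have supremum $\U$, by the first assertion. Hence $\cF=M$, and Theorem \ref{vNthm} is proved.

\begin{rem}
All our arguments rest on exchanging two copies of a tensor factor. For product systems of correspondences, the setting of \cite{Ske08}, there is in general no such exchange, and we make no claim about the existence of units there.
\end{rem}

\end{document}
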